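\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bM}{\mathbb M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}

\title{Uniform boundedness of finite orbits on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K3 surfaces, uniform boundedness, Vojta's inequality}
\subjclass[2020]{Primary 37P35, Secondary 14J28, 11G50}

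\begin{document}

\begin{abstract}
We bound the size of a finite orbit of rational points, under any group of automorphisms of any K3 surface over a number field, in terms of the degree of the field alone. For automorphisms of positive entropy we bound in the same way the number of rational periodic points outside the periodic curves. The main Diophantine input is Vojta's height inequality, a proof of which was released by OpenAI in December 2026. We combine it with Hodge theory and with the hyperbolic geometry of the ample cone.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a K3 surface over a number field $K$, let $G$ be a subgroup of $\Aut(X)$, and let $x\in X(K)$ be a point whose $G$-orbit is finite. If $G$ acts by translations along an elliptic fibration and $x$ lies on a smooth fiber, then the orbit is a coset of a group of rational torsion points. By Merel's theorem \cite{Merel}, its size is bounded in terms of $[K:\Q]$. Most automorphisms of interest preserve no fibration, but the question still makes sense.

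\begin{question}\label{question}
Is the size of a finite $G$-orbit in $X(K)$ bounded in terms of $[K:\Q]$ alone?
\end{question}

This is the K3 form of the uniform boundedness problem of Morton and Silverman \cite{MS}. Their conjecture concerns endomorphisms of $\bP^N$ of a given degree, which form a single algebraic family. In Question~\ref{question} neither the degree of the surface nor that of the automorphisms is fixed, so one constant has to serve for infinitely many families.

Bounds that depend on a prime of good reduction come from $p$-adic methods; see Fakhruddin \cite{Fakh} and Bell, Ghioca and Tucker \cite{BGT}. For a fixed automorphism of positive entropy, the canonical heights of Silverman \cite{SilK3} and Kawaguchi \cite{Kaw} show that only finitely many rational periodic points lie outside the periodic curves. Cantat and Dujardin \cite{CD} proved finiteness theorems for the finite orbits of a large group on a fixed surface. In dimension one, Looper \cite{Looper} deduced uniform boundedness for unicritical polynomials from consequences of Vojta's conjecture. We answer Question~\ref{question} in general.

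\begin{theorem}\label{main}
For every $d\ge1$ there is an integer $B(d)$ with the following property. If $X$ is a K3 surface over a number field $K$ of degree at most $d$, and $G$ is any subgroup of $\Aut(X)$, then every finite $G$-orbit in $X(K)$ has at most $B(d)$ elements.
\end{theorem}

The essential case is that of one automorphism of positive entropy, where more is true.

\begin{theorem}\label{entropy}
For every $d\ge1$ there is an integer $B'(d)$ with the following property. If $f$ is an automorphism of positive entropy of a K3 surface $X$ over a number field $K$ of degree at most $d$, then at most $B'(d)$ periodic points of $f$ in $X(K)$ lie outside the $f$-periodic curves.
\end{theorem}

Both theorems rest on Vojta's height inequality \cite{Vojta}, which we take from the recent preprint \cite{OAI} and state as Theorem~\ref{vojta}. We have not checked its proof. A reader who prefers not to rely on it may read our results as consequences of Vojta's conjecture. We do not compute the constants.

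Three earlier ideas enter the argument. Passing to fiber powers to obtain uniformity is due to Caporaso, Harris and Mazur \cite{CHM}. Proving that level covers are of general type in order to bound level structures is the method of Abramovich and V\'arilly-Alvarado \cite{AV} and Brunebarbe \cite{Brun}, and, over a curve, of Cadoret and Tamagawa \cite{CT}. Following heights along a geodesic of the ample cone, through its excursions into cusps, is the method of Filip and Tosatti \cite{FT}. To remove the dependence on $f$, we show that at every point of the axis of $f$, outside the cusps, the rational periodic points lie on a curve of bounded degree. A curve that carries many of them must then keep bounded degree along the whole axis, and so is periodic.

The paper is arranged as follows. In Section~\ref{prelim} we reduce to a single family of surfaces and show that its points of small height lie on curves of bounded degree. In Section~\ref{axis} we bound the heights of periodic points, with constants independent of the automorphism. Section~\ref{proofs} contains the proofs of the two theorems, and Section~\ref{apps} gives some applications.

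\begin{notation}
Heights are absolute and logarithmic. A bar over a variety defined over a field $K$ denotes base change to $\overline K$, except in Lemma~\ref{covers}, where it denotes a compactification. Curves and their components are taken over $\overline K$. We write $g_*=(g^{-1})^*$ for an automorphism $g$.
\end{notation}

\section{Preliminary results on families of K3 surfaces}\label{prelim}

The purpose of this section is to place any sequence of K3 surfaces over fields of bounded degree in one algebraic family, and to locate the rational points of small height in that family.

\subsection{Vojta's inequality}
We need only the case of the empty divisor of \cite[Theorem A]{OAI}.

\begin{theorem}\label{vojta}
Let $W$ be a smooth projective variety over a number field $k$, let $A$ be an ample divisor, let $r\ge 1$ and let $\varepsilon>0$. There are a proper closed subset $Z\subset W$ and a constant $c$ such that
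$$h_{K_W}(P)\le \frac{\log|\operatorname{disc}k(P)|}{[k(P):\Q]}+\varepsilon h_A(P)+c$$
for all algebraic points $P\notin Z$ with $[k(P):k]\le r$.
\end{theorem}

In particular, a variety of general type and positive dimension over a number field does not have a dense set of rational points.

\subsection{Finiteness of N\'eron--Severi lattices}
We need the finiteness conjectures of Coleman and Shafarevich. They are tools here, and we derive them from Theorem~\ref{vojta} without claiming priority.

\begin{lem}\label{covers}
Let $\bM$ be a torsion-free polarizable variation of $\Z$-Hodge structure on a smooth connected complex variety $Z$. Suppose that no nonzero vector has a finite monodromy orbit. Then, for all large primes $\ell$, every connected component of the cover $(\bM/\ell\bM)\setminus\{0\}$ of $Z$ dominates a variety of general type and positive dimension.
\end{lem}

\begin{proof}
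Let $M$ be a fiber, $\Pi\subset\operatorname{GL}(M)$ the monodromy group, $\mathbf G$ the identity component of its Zariski closure, and $\Pi^0=\Pi\cap\mathbf G$. The group $\mathbf G$ and the $\Pi$-module $M_\Q$ are semisimple, and the isotypic summands of $M_\Q$ are subvariations \cite[\S4.2]{Deligne}. Write $Z_v$ for the component through a nonzero $v\in M/\ell M$, and $\Pi_v$ for the stabilizer of $v$.

For large $\ell$, the vector $v$ has a nonzero projection to some isotypic summand, and $Z_v$ dominates the corresponding component. If $\Pi_v\Pi^0\neq\Pi$, we may replace $Z$ by the cover defined by $\Pi_v\Pi^0$, and there are only finitely many such covers. By induction on $\operatorname{rank}M+[\Pi:\Pi^0]$, we may therefore assume that $M_\Q$ is isotypic, and consider only those $v$ with $\Pi v=\Pi^0v$.

\smallskip
\emph{Step 1: a given $U\in\Pi\setminus\{1\}$ fixes a proportion $O(1/\ell)$ of $\Pi v$.}
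The algebra spanned by $\Pi$ in $\End(M_\Q)$ is simple, so some nonzero integer has the form $\sum a_j(U-1)b_j$ with $a_j,b_j\in\Z[\Pi]$. Hence $U$ does not fix all of $\Pi v=\Pi^0v$ when $\ell$ is large. The linear condition $(U-1)gv=0$ on $g$ thus defines a proper subvariety of bounded degree of $\mathbf G_{\mathbb F_\ell}$, which has $O(\ell^{\dim\mathbf G-1})$ rational points. The image of $\Pi^0$ has bounded index in $\mathbf G(\mathbb F_\ell)$ by \cite{Nori}, and the claim follows.

\smallskip
\emph{Step 2: a pluricanonical form.}
Let $\Theta\subset\Pi$ be the finite normal subgroup that fixes pointwise the image of the lifted period map. Choose a neat normal subgroup $\Pi'\subset\Pi$ of finite index. The closure $P'$ of the period image modulo $\Pi'$ is an algebraic variety, dominated by a finite cover of $Z$ \cite{BBT}. Let $P$ be its quotient by $\Pi/\Pi'$. Then $p=\dim P>0$, since $\Pi$ is infinite. Over a dense open subset of $P$, the period domain provides a connected Galois covering with group $\Pi/\Theta$. The variety $Z_v$ dominates the associated cover $P_v\to P$ with fiber $\Theta\backslash\Pi v$. We shall show that $P_v$ is of general type.

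Choose a smooth projective model $\overline P$ on which the covering is unramified outside a simple normal crossing divisor $D$, and an effective ample divisor $A$ on $\overline P$. For a divisorial valuation $\nu$ of $\C(P)$, let $U_\nu\in\Pi/\Theta$ be the local monodromy and let $m_\nu\le\infty$ be its order. For a rational $a$-canonical form $\omega$, let $o_\nu(\omega)$ be its order along $\nu$ plus $a$. In a finite cover, $o_\nu$ is multiplied by the ramification index. We claim that for some $a\ge1$ there is an $\omega\ne0$ with
\begin{equation}\label{order}
o_\nu(\omega)\ge a/m_\nu+\nu(A+D)\qquad\text{for all }\nu.
\end{equation}

To see this, take a smooth projective model $q:\overline{P'}\to\overline P$ with simple normal crossing boundary. Let $D'$ be the union of the boundary components whose monodromy is nontrivial; this monodromy is unipotent. The variation extends to the complement of $D'$ and its period map is generically immersive, so $K_{\overline{P'}}+D'$ is big \cite{Zuo,BC}. Choose a nonzero section of $a_0(K_{\overline{P'}}+D')-q^*(A+D)$ for some $a_0$. A positive combination of nonzero local monodromy logarithms is nonzero \cite{CK}, so every valuation centered in $D'$ has infinite monodromy. If $m_\nu<\infty$, the valuations of $\C(P')$ above $\nu$ are therefore not centered in $D'$. Their ramification index is $m_\nu$, because $\Pi'$ is torsion-free. The product of the Galois conjugates of our section thus descends to a form satisfying \eqref{order}.

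\smallskip
\emph{Step 3: counting sections.}
Let $n$ be the degree of $P_v\to P$. Take a toroidal resolution of the normalization of $\overline P$ in $P_v$. Let $g$ be a section of the pullback of $kA$, viewed as a rational function. Let $\nu'$ be a prime divisor of the resolution, lying over $\nu$ with ramification index $r$. By \eqref{order}, the form $g\omega^k$ is regular along $\nu'$ if $r=m_\nu$ or if $r\nu(D)\ge a$. Call $\nu'$ \emph{bad} otherwise. The form is also regular along a bad $\nu'$ if the section $g$ vanishes there to order $ka$.

If $\nu'$ is bad, then $\nu$ is monomial with respect to $D$, $\nu(D)<a$, and $r<\min(a,m_\nu)$. These $\nu$ form a finite set independent of $\ell$, and we realize them as smooth divisors $D_\nu$ on a fixed smooth toroidal blow-up of $\overline P$. Let $Q$ be the normalization of that blow-up in $P_v$. Each bad valuation is a prime divisor $E\subset Q$, of some degree $n_E$ over $D_\nu$. The sum of the $n_E$ over a given $D_\nu$ is at most the number of cycles of $U_\nu$ on $\Theta\backslash\Pi v$ of length less than $\min(a,m_\nu)$. Step 1 therefore gives $\sum_E n_E=O(n/\ell)$.

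Filter $H^0(Q,kA)$ by the order $j<ka$ of vanishing along $E$. Let $s$ be the section defining $D_\nu$, and let $g_0$ have order exactly $j$. Since the cover is toroidal, $E$ is normal and meets no other component above $D_\nu$. Hence $g\mapsto(gg_0^{r-1}/s^j)|_E$ embeds the $j$th graded piece in $H^0(E,rkA-jD_\nu)$. For $k$ large, this space has dimension $O(n_Ek^{p-1})$, with a constant independent of $\ell$. Thus the vanishing conditions at all bad divisors have codimension $O(nk^p/\ell)$, while $h^0(Q,kA)\sim n(A^p)k^p/p!$. For large $\ell$ we obtain $\gg k^p$ regular $ka$-canonical forms, as required.
\end{proof}

\begin{prop}\label{lattices}
As $X$ runs over the K3 surfaces over number fields of degree at most $d$, the lattices $\NS(\overline X)$ fall into finitely many isomorphism classes.
\end{prop}

\begin{proof}
Orr, Skorobogatov and Zarhin \cite{OSZ} proved that this follows from Coleman's conjecture: the rings $\End(\overline A)$, for abelian varieties $A$ of bounded dimension over number fields of bounded degree, fall into finitely many isomorphism classes.

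By Weil restriction and Zarhin's trick, $\overline A$ is a direct factor of $\overline{A'}$, where $A'$ is principally polarized over $\Q$ and has bounded dimension. So $\End(\overline A)=\epsilon R\epsilon$ for an idempotent $\epsilon$ of $R=\End(\overline{A'})$. By the Jordan--Zassenhaus theorem, a given $R$ yields finitely many such rings. The principally polarized abelian varieties over $\Q$ of a given dimension are all fibers, at rational points, of one abelian scheme over a Hilbert scheme of finite type. By Noetherian induction, it suffices to prove the following for an abelian scheme $\mathcal A$ over a smooth geometrically connected $\Q$-variety $Z$: the points $s\in Z(\Q)$ at which $\End(\overline{\mathcal A_s})$ is larger than at the geometric generic point are not dense.

Let $\mathbb E$ be the variation with fibers $\End H_1(\mathcal A_s(\C),\Z)$. Let $\bM$ be the quotient of $\mathbb E\otimes\mathbb E$ by the sublattice of vectors with finite monodromy orbit. By semisimplicity, Lemma~\ref{covers} applies to $\bM$; fix a large prime $\ell$. The geometric fundamental group is normal in the arithmetic one, so $\bM\otimes\Z_\ell$ is an \'etale local system on $Z$ over $\Q$.

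At a point $s$ as above, some $\varphi\in\End(\overline{\mathcal A_s})$ has an infinite monodromy orbit, by the theorem of the fixed part. Let $\varphi_1,\dots,\varphi_m$ be its Galois conjugates. The stabilizer of $t=\sum\varphi_j\otimes\varphi_j$ in the monodromy group preserves the span of the $\varphi_j$, a lattice in it, and a definite form on its dual. It thus acts on this span through a finite group, and so $t$ has an infinite orbit. Hence $t$ gives a nonzero Galois-invariant vector of $\bM_s\otimes\Z_\ell$. After dividing by a power of $\ell$, we get a rational point of $(\bM/\ell\bM)\setminus\{0\}$ above $s$.

If these $s$ were dense, some geometric component of this cover would have dense rational points. It dominates a variety of general type over $\C$, and hence, by specialization, over a number field. This contradicts Theorem~\ref{vojta}.
\end{proof}

\subsection{Reduction to one family}
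We use the following standard facts about a K3 surface $X$ in characteristic zero; see \cite{Huy,Sterk}.

\begin{enumerate}
\item[(K1)] The actions on divisors and on $2$-forms embed $\Aut(\overline X)$ in $O(\NS(\overline X))\times\mu_n$ with $n\le66$. So all divisor classes and all automorphisms of $\overline X$ are defined over an extension of absolutely bounded degree.
\item[(K2)] The nef cone is a chamber for the reflections in the classes of square $-2$. The group $\Aut(\overline X)$ is finitely generated, and its image has finite index in the stabilizer of this chamber. There is a rational polyhedral cone of nef classes whose translates contain all nef classes of positive square.
\item[(K3)] A primitive nef class $e$ with $e^2=0$ is the fiber class of a genus one fibration $\pi_e:\overline X\to\bP^1$, which has at least $3$ and at most $24$ singular fibers.
\end{enumerate}

\begin{prop}\label{family}
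Let $X_i$ be a sequence of K3 surfaces over number fields $K_i$ of bounded degree, with $X_i(K_i)\ne\emptyset$. After passing to a subsequence and to extensions of the $K_i$ of bounded degree, there is a smooth projective family $\cX\to S$, over a smooth geometrically irreducible variety over a number field, with $X_i\cong\cX_{s_i}$ for points $s_i\in S(K_i)$, such that
\begin{enumerate}
\item each proper closed subset of $S$ contains $s_i$ for only finitely many $i$;
\item the period map is generically finite and the local monodromies at infinity are unipotent;
\item the N\'eron--Severi lattice $\Lambda$ of the geometric generic fiber is generated by line bundles on $\cX$, and it maps isomorphically onto each $\NS(\overline{X_i})$, preserving nef cones;
\item the automorphism group $\Gamma$ of the geometric generic fiber acts on $\cX$ over $S$, and its image in each $\Aut(\overline{X_i})$ has finite index.
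\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{lattices} and (K2), we may assume that the lattices $\NS(\overline{X_i})$, with their nef cones, are all isomorphic. By (K1), we may then assume that the $X_i$ carry polarizations of the same degree, and that each $\NS(\overline{X_i})$ is generated by curves of bounded degree. The moduli stack of K3 surfaces with such a polarization has an \'etale atlas of finite type, to which the $X_i$ lift after extensions of bounded degree. Let $S$ be a minimal closed subset of the atlas, over $\overline\Q$, that contains $s_i$ for infinitely many $i$. This gives (1), and the period map is generically finite by the local Torelli theorem.

We are free to shrink $S$ and to pass to finite \'etale covers. So we can arrange (2), and we can extend generators of $\Lambda$ and of $\Gamma$ over $S$. The relative Hilbert scheme of divisors of bounded degree has finitely many components. By (1), for large $i$ only those that dominate $S$ meet the fiber over $s_i$. Hence the injective map $\Lambda\to\NS(\overline{X_i})$ is onto. The remaining assertions follow from (K1) and (K2).
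\end{proof}

We keep this family until the end of the proof of Theorem~\ref{entropy}. Constants may depend on the family and on the bound for $[K_i:\Q]$, but not on $i$. We shall shrink $S$ finitely many times, discarding finitely many $i$.

Embed $S$ in a projective space and put $H_i=1+h(s_i)$. Embed $\cX$ in $\bP^N_S$ by a very ample class $A\in\Lambda$. Degrees of curves, and the height $h(y)$ of a point of $X_i$, refer to this embedding. Choose heights $h_L$ on $\cX$ that depend linearly on $L\in\Lambda_\R$, and fix a norm on $\Lambda_\R$. In a projective family, the usual properties of Weil heights hold on the fiber over $s$ with $O(1)$ replaced by $O(1+h(s))$; see \cite{Sil83,CS}. For example, for each fixed $g\in\Gamma$,
\begin{equation}\label{functorial}
h_L(gy)=h_{g^*L}(y)+O_g(\|L\|H_i)\qquad\text{for }y\in X_i(\overline\Q).
\end{equation}

\subsection{Points of small height}

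\begin{prop}\label{sparse}
For every $c$ there is an $m$ such that, for all large $i$, the set $\Sigma_i=\{y\in X_i(K_i):h(y)\le cH_i\}$ lies on a curve of degree at most $m$.
\end{prop}

\begin{proof}
If $S$ is a point, then $\Sigma_i$ has bounded size by Northcott's theorem. So let $\dim S>0$. Then $H_i\to\infty$, again by Northcott's theorem.

Let $\widehat S$ be a smooth compactification with normal crossing boundary, and let $\mathcal L$ be the canonical extension to $\widehat S$ of the line bundle of relative $2$-forms. It is big, since the period map is generically finite. Let $p:W_n\to\widehat S$ be a smooth projective compactification of the $n$th fiber power of $\cX\to S$. If $\omega$ is a local generator of $\mathcal L$, then $\int_{\cX_s}|\omega|^2$ grows at most like a power of a logarithm near the boundary \cite{CKS}. For a local holomorphic volume form $\eta$ on $\widehat S$, the form $\eta\wedge\omega_1\wedge\dots\wedge\omega_n$ on the fiber power is therefore square integrable, so it extends holomorphically to $W_n$. Thus $K_{W_n}-p^*(K_{\widehat S}+n\mathcal L)$ is effective. For points $P$ above $s_i$ and outside a proper closed subset of $W_n$, we obtain
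\begin{equation}\label{lower}
h_{K_{W_n}}(P)\ge(n\delta-c')H_i-O_n(1),
\end{equation}
where $\delta>0$ and $c'$ do not depend on $n$.

Now let $P\in\Sigma_i^n$. Its field of definition lies in $K_i$, so it is generated by at most $[K_i:\Q]$ of its coordinates. Each of these has height $O(H_i)$. The discriminant term in Theorem~\ref{vojta} is therefore at most $c''H_i$, with $c''$ \emph{independent of $n$}. Outside a proper closed subset, an ample height of $P$ is $O_n(H_i)$. Fix $n$ with $n\delta>c'+c''+1$ and take $\varepsilon$ small. Comparing \eqref{lower} with Theorem~\ref{vojta}, we find a proper closed subset of $W_n$ that contains $\Sigma_i^n$ for all large $i$.

Hence, for some fixed $m'$ and all large $i$, a nonzero section of $(m'A)^{\boxtimes n}$ on $X_i^n$ vanishes on $\Sigma_i^n$. A tensor power of an injective linear map is injective, so some nonzero section of $m'A$ vanishes on $\Sigma_i$.
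\end{proof}

\section{Heights along the axis of an automorphism}\label{axis}

The aim of this section is Proposition~\ref{heightbound}, which bounds the heights of suitable translates of a periodic point by a constant multiple of $H_i$. The constant does not depend on the automorphism. We drop the index $i$ and write $X$, $K$ and $H$.

\subsection{Cusps}
Let $\cN$ be the set of nef classes $w\in\Lambda_\R$ with $w^2=1$. It is a convex subset of a hyperbolic space, and $\Gamma$ acts on it properly. A \emph{cusp} is a primitive nef class $e\in\Lambda$ with $e^2=0$, and its \emph{horoball} is $\{w\in\cN:w\cdot e<1/2\}$. Let $\cN_0$ be the complement in $\cN$ of all the horoballs.

\begin{lem}\label{cusps}
\begin{enumerate}
\item Distinct horoballs are at distance at least $\log2$.
\item There is a compact set $\Omega\subset\cN_0$ whose $\Gamma$-translates cover $\cN_0$.
\item If $w\in\cN$ and $w\cdot e=1/2$, then every irreducible curve orthogonal to $w$ lies in a singular fiber of $\pi_e$.
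\end{enumerate}
\end{lem}

\begin{proof}
For isotropic $e,e'$ in the closure of the positive cone, the Cauchy--Schwarz inequality in $w^\perp$ gives
\begin{equation}\label{cs}
e\cdot e'\le2(w\cdot e)(w\cdot e').
\end{equation}
Distinct cusps have $e\cdot e'\ge1$, so $w\cdot e\le1/2$ implies $w\cdot e'\ge1$. As $\log(w\cdot e')$ is $1$-Lipschitz in $w$, we get (1).

For (2), intersect $\cN_0$ with the polyhedral cone of (K2). Write its elements as $w=\sum a_jr_j$, where $a_j\ge0$ and the $r_j$ are primitive integral generators. Then $1=w^2\ge a_j(w\cdot r_j)$. Also $w\cdot r_j\ge1/2$, either because $r_j$ is a cusp or by the Hodge index theorem. So the $a_j$ are bounded.

In (3), such a curve $C$ has $C^2=-2$. The reflection $e'=e+(C\cdot e)C$ of $e$ satisfies $w\cdot e'=1/2$ and $e\cdot e'=(C\cdot e)^2$. Now \eqref{cs} forces $C\cdot e=0$.
\end{proof}

Let $\cE$ be the finite set of cusps $e$ with $w\cdot e=1/2$ for some $w\in\Omega$. We may assume that their fibrations extend to morphisms $\cX\to\bP^1_S$.

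\begin{lem}\label{big}
There are a constant $c$ and a curve $Z_0\subset X$ of bounded degree such that, for $w\in\Omega$ and $y\notin Z_0$,
$$h(y)\le c\,(\max\{h_w(y),0\}+H).$$
If $w\cdot e=1/2$ for some $e\in\cE$, then the same inequality holds for every $y$ on a smooth fiber of $\pi_e$.
\end{lem}

\begin{proof}
Each $w\in\Omega$ is nef and big. On the generic fiber there is thus an effective $\Q$-divisor $N$, supported on curves orthogonal to $w$, with $w-N$ ample. The same $N$ works throughout a neighborhood of $w$, and $h_N\ge-O(H)$ outside its support. Cover $\Omega$ by finitely many such neighborhoods. For the second assertion, do the same for the compact set $\Omega\cap\{w\cdot e=1/2\}$ and use Lemma~\ref{cusps}(3).
\end{proof}

Let $e\in\cE$. By (K3), its stabilizer in $\Gamma$ acts on the base of $\pi_e$ through a finite group. It also acts through a finite group on the negative definite lattice $e^\perp/e$. It therefore has a subgroup $T_e\cong\Z^r$ of finite index that acts by translations on the smooth fibers and trivially on $e^\perp/e$. Write $|\tau|$ for the sup norm on $T_e\otimes\R$. Each $\tau\in T_e$ acts on $\Lambda$ as an Eichler transvection:
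\begin{equation}\label{eichler}
\tau^*L=L+(L\cdot e)u_\tau-\bigl(L\cdot u_\tau+\tfrac12(L\cdot e)u_\tau^2\bigr)e.
\end{equation}
Here $\tau\mapsto u_\tau$ is an injective homomorphism onto a discrete subgroup of a fixed complement of $\R e$ in $e^\perp_\R$. In particular $-u_\tau^2\asymp|\tau|^2$.

\begin{lem}\label{quadratic}
For $e\in\cE$, $\tau\in T_e$ and $y\in X(\overline\Q)$,
$$|h_L(\tau y)-h_{\tau^*L}(y)|\ll(1+|\tau|^2)\|L\|H.$$
\end{lem}

\begin{proof}
By \eqref{eichler}, $\|\tau^*L\|\ll(1+|\tau|^2)\|L\|$. So the assertion does not depend on the linear choice of heights, and we may take $h_e=h\circ\pi_e$. Put $\delta_\tau(L,y)=h_L(\tau y)-h_{\tau^*L}(y)$. Then $\delta_\tau(e,y)=0$. Write $\tau=\tau_1\cdots\tau_n$ as a product of $n\ll|\tau|$ standard generators and their inverses. We have
$$\delta_\tau(L,y)=\sum_{j=1}^n\delta_{\tau_j}\bigl((\tau_1\cdots\tau_{j-1})^*L,\ \tau_{j+1}\cdots\tau_ny\bigr).$$
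By \eqref{eichler}, each class on the right has norm $O(n\|L\|)$ modulo $\R e$. Now apply \eqref{functorial} to the generators.
\end{proof}

\begin{lem}\label{convex}
For every $c$ there is a $c'$ with the following property. Let $e\in\cE$ and $\tau\in T_e$, and let $y$ lie on a smooth fiber of $\pi_e$. If $h(y)\le cH$ and $h(\tau y)\le cH$, then $h(\tau'y)\le c'H$ for every $\tau'\in T_e$ within distance $1$ of the segment from $0$ to $\tau$ in $T_e\otimes\R$.
\end{lem}

\begin{proof}
Let $E$ be the fiber and put $n=A\cdot e$. Define $\iota:E\to\operatorname{Jac}(E)$ by $\iota(z)=[nz-A|_E]$. The pullback of the origin is linearly equivalent to $nA|_E$. The point of $S\times\bP^1$ below $E$ has height $O(H)$. The comparison of Weil and N\'eron--Tate heights in families \cite[Theorem A]{Sil83} thus gives
$$\widehat h(\iota(z))=nh(z)+O(H)\qquad\text{for }z\in E.$$
Since $T_e$ acts by translations, $\tau'\mapsto\widehat h(\iota(\tau'y))^{1/2}$ is a seminorm of an affine function. So it extends to a convex function on $T_e\otimes\R$. It is $O(H^{1/2})$ at $0$, at $\tau$, and, by \eqref{functorial}, at the generators. Hence it is $O(H^{1/2})$ on the segment, and its Lipschitz constant is $O(H^{1/2})$.
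\end{proof}

\subsection{The axis}
Let $f\in\Gamma$ have spectral radius $\lambda\ge2$ on $\Lambda$. There are nef isotropic classes $\theta^\pm$ with $f^*\theta^\pm=\lambda^{\pm1}\theta^\pm$ and $2\theta^+\cdot\theta^-=1$. The axis of $f$ is the unit speed geodesic
$$v(t)=\exp(t)\theta^++\exp(-t)\theta^-\in\cN,$$
and $f^*v(t)=v(t+\log\lambda)$. Neither $\theta^\pm$ is proportional to an integral class. So the set of times spent in any one horoball is a bounded interval, which we call an \emph{excursion} if it is nonempty.

Mark the endpoints of all excursions. By Lemma~\ref{cusps}(1), we can cut the remaining intervals into pieces with lengths between $\log2$ and $2\log2$, invariantly under translation by $\log\lambda$. We get an increasing sequence $(t_j)_{j\in\Z}$ and an integer $J\ge1$ with
$$v(t_j)\in\cN_0,\qquad t_{j+2}-t_j\ge\log2,\qquad t_{j+J}=t_j+\log\lambda.$$
Choose $g_j\in\Gamma$ such that
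$$w_j:=(g_j)_*v(t_j)\in\Omega\qquad\text{and}\qquad g_{j+J}=g_jf,$$
and put $\sigma_j=g_{j+1}g_j^{-1}$.

\begin{lem}\label{steps}
There is a finite set $\Phi\subset\Gamma$, independent of $f$, such that for each $j$ one of the following holds:
\begin{enumerate}
\item[(a)] $\sigma_j\in\Phi$;
\item[(b)] $\sigma_j=\varphi\tau$ with $\varphi\in\Phi$ and $\tau\in T_e$, where $e$ and $e'=\varphi_*e$ lie in $\cE$ and $w_j\cdot e=w_{j+1}\cdot e'=1/2$.
\end{enumerate}
In both cases, for $\sigma=\sigma_j^{\pm1}$ and with a constant independent of $f$,
\begin{equation}\label{steperror}
|h_L(\sigma y)-h_{\sigma^*L}(y)|\ll\exp(t_{j+1}-t_j)\|L\|H.
\end{equation}
\end{lem}

\begin{proof}
If $(t_j,t_{j+1})$ is not an excursion, then $\sigma_j$ moves a point within distance $2\log2$ of $\Omega$ into $\Omega$. Only finitely many elements of $\Gamma$ do so, and \eqref{steperror} follows from \eqref{functorial}.

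If it is an excursion into the horoball of $e_0$, put $e=(g_j)_*e_0$ and $e'=(g_{j+1})_*e_0$. These cusps lie in $\cE$, and the elements of $\Gamma$ taking $e$ to $e'$ form finitely many cosets $\varphi T_e$. This gives (b). By \eqref{eichler},
$$\cosh(t_{j+1}-t_j)=w_j\cdot\tau^*(\varphi^*w_{j+1})=-\tfrac18u_\tau^2+O(1+|\tau|).$$
So $1+|\tau|^2\ll\exp(t_{j+1}-t_j)$, and \eqref{steperror} follows from Lemma~\ref{quadratic}, \eqref{functorial}, and the bound $\|(\tau^{\pm1})^*L\|\ll(1+|\tau|^2)\|L\|$.
\end{proof}

\begin{prop}\label{heightbound}
There is a constant $c_0$, independent of $f$, such that for every periodic point $y\in X(\overline\Q)$ of $f$ and every $j$:
\begin{enumerate}
\item either $g_jy\in Z_0$ or $h(g_jy)\le c_0H$;
\item in case \textup{(b)} of Lemma~\ref{steps}, if $g_jy$ lies on a smooth fiber of $\pi_e$, then $h(g_jy)\le c_0H$ and $h(\tau g_jy)\le c_0H$.
\end{enumerate}
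\end{prop}

\begin{proof}
Put $\theta_j^\pm=\exp(\pm t_j)(g_j)_*\theta^\pm$. These classes are nef and their sum is $w_j\in\Omega$, so their norms are bounded independently of $f$ and $j$. Let
$$a_j=\exp(-t_j)\,h_{\theta_j^+}(g_jy).$$
Since $\sigma_j^*\theta^+_{j+1}=\exp(t_{j+1}-t_j)\theta_j^+$, the estimate \eqref{steperror} gives
$$|a_{j+1}-a_j|\ll\exp(-t_j)H.$$
As $y$ is periodic, the points $g_jy$ form a finite set, and so $a_j\to0$ as $j\to\infty$. Summing, and using $t_{j+2}-t_j\ge\log2$, we get $|h_{\theta_j^+}(g_jy)|\ll H$. The same argument with $\sigma_j^{-1}$ and $j\to-\infty$ gives $|h_{\theta_j^-}(g_jy)|\ll H$. Hence $|h_{w_j}(g_jy)|\ll H$, and (1) follows from Lemma~\ref{big}.

In (2), the point $g_{j+1}y=\varphi\tau g_jy$ lies on a smooth fiber of $\pi_{e'}$. The second part of Lemma~\ref{big} bounds the heights of $g_jy$ and $g_{j+1}y$, and \eqref{functorial} for $\varphi^{-1}$ then bounds that of $\tau g_jy$.
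\end{proof}

\section{Proofs of the main results}\label{proofs}

We treat a single automorphism of positive entropy first, and then pass to arbitrary groups.

\begin{proof}[Proof of Theorem~\ref{entropy}]
If the theorem fails, there is a sequence $(X_i,K_i,f_i)$, with $[K_i:\Q]\le d$, for which the sets $P_i$ of rational periodic points outside the periodic curves have $|P_i|\to\infty$. Apply Proposition~\ref{family}. Replacing $f_i$ by a power does not change $P_i$, so we may assume that $f_i$ lies in $\Gamma$ and has spectral radius at least $2$. We drop the index $i$, which is taken large, and bound $|P|$. Below, ``bounded'' means bounded independently of $i$, $f$ and $j$.

Let $c_1\ge c_0$ be the constant given by Lemma~\ref{convex} for $c=c_0$. By Proposition~\ref{sparse}, there are a constant $m$ and a curve $Z\subset X$ of degree at most $m$ that contains $Z_0$ and all $y\in X(K)$ with $h(y)\le c_1H$. By Proposition~\ref{heightbound}(1),
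\begin{equation}\label{inZ}
g_jP\subset Z\qquad\text{for all }j.
\end{equation}
Let $b$ be a large constant, and suppose that $|P|>mb$. Then there is an irreducible curve $C$ with $g_0C\subset Z$ and $|C\cap P|>b$. We prove by induction that
\begin{equation}\label{persist}
C_j:=g_jC\subset Z\qquad\text{for all }j\ge0.
\end{equation}
Assume that $C_j\subset Z$, so that $\deg C_j\le m$. By \eqref{inZ}, the curve $C_{j+1}=\sigma_jC_j$ meets $Z$ in more than $b$ points. By B\'ezout's theorem, it is enough to bound its degree by a constant independent of $b$.

In case (a) of Lemma~\ref{steps} this is clear. In case (b), it is clear if $C_j$ lies in a fiber of $\pi_e$, since $\tau C_j$ does too, and also if $|\tau|<m$. We show that the remaining case, in which $C_j\cdot e>0$ and $|\tau|\ge m$, cannot occur.

In that case, round the vectors $k\tau/|\tau|$, for $k=0,\dots,m$, to nearest lattice points. This gives distinct $\tau_0,\dots,\tau_m\in T_e$, of norm at most $m$, within distance $1$ of the segment from $0$ to $\tau$. The curves $\tau_kC_j$ have bounded degree, and they are distinct by \eqref{eichler}. Only boundedly many points of $C_j$ lie on singular fibers. For every other point $z\in C_j\cap g_jP$, Proposition~\ref{heightbound}(2) and Lemma~\ref{convex} give $h(\tau_kz)\le c_1H$, and so $\tau_kz\in Z$. Thus each $\tau_kC_j$ meets $Z$ in at least $b-O(1)$ points. For large $b$, all $m+1$ of these curves lie in $Z$, which contradicts $\deg Z\le m$.

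This proves \eqref{persist} for a value of $b$ independent of $i$ and $f$. Taking $j=nJ$, we see that $g_0f^nC$ is a component of $Z$ for every $n\ge0$. So $C$ is periodic, contrary to the definition of $P$. Hence $|P|\le mb$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $O=Gx$ be a finite orbit. By (K1), we may assume that Galois acts trivially on $\NS(\overline X)$, so that every $(-2)$-curve is defined over $K$. We may always replace $G$ by a subgroup of bounded index. A finite orbit in $\bP^1(K)$ of a subgroup of $\operatorname{PGL}_2(K)$ has bounded size. Indeed, if it has at least three points, then the subgroup is finite, and its order is bounded in terms of $[K:\Q]$.

Suppose first that $G$ contains an element of positive entropy. By \cite[Theorem D]{CD}, it contains one, say $f$, such that every $f$-periodic curve has a finite $G$-orbit. The union of the $f$-periodic curves is then $G$-invariant. If $O$ is disjoint from it, Theorem~\ref{entropy} bounds $|O|$. The periodic curves are orthogonal to the nef and big class $\theta^++\theta^-$, so they are $(-2)$-curves and there are at most $19$ of them. If $x$ lies on one, we pass to its stabilizer and use the bound for $\bP^1$.

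Suppose now that every element of $G$ has zero entropy. Then $G$ acts on hyperbolic space as an elementary discrete group, so it is finite or fixes a cusp $e$. In the first case its order is bounded, by (K1) and Minkowski's bound for finite subgroups of $\operatorname{GL}_{20}(\Z)$. In the second case, (K3) lets us assume that $G$ preserves every fiber of $\pi_e$ and every component of a fiber. If the fiber through $x$ is smooth, a subgroup of index at most $6$ acts on it by translations, and Merel's theorem bounds $|O|$. Otherwise $O$ lies on a component of a singular fiber. It is then the singular point of that component, or it lifts to the normalization $\bP^1$. In all cases $|O|$ is bounded.
\end{proof}

\section{Applications}\label{apps}

Because the bound depends only on the degree, it extends to other surfaces and to larger fields.

\begin{cor}\label{fields}
For every $d$ there is an integer $B''(d)$ with the following property. Let $K$ be an extension of degree at most $d$ of $\Q(t_1,\dots,t_n)$, for any $n\ge0$. Let $X$ be a K3 surface or an Enriques surface over $K$, and let $G\subset\Aut(\overline X)$ be a subgroup. If the $G$-orbit of a point of $X(K)$ is finite, then it has at most $B''(d)$ elements.
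\end{cor}

\begin{proof}
For an Enriques surface, every automorphism lifts to the K3 cover, and the point lifts over an extension of degree at most $2$. So we may assume that $X$ is a K3 surface. By (K1), we may assume that $G$ is defined over $K$. Replace $G$ by a finitely generated subgroup with the same orbit. Now specialize the $t_j$ to rational numbers at which $X$ stays smooth, the generators stay automorphisms, and the points of the orbit stay distinct. The residue fields have bounded degree over $\Q$, so Theorem~\ref{main} applies.
\end{proof}

The exception for periodic curves in Theorem~\ref{entropy} disappears when $X$ has no $(-2)$-curve.

\begin{example}
Let $X\subset(\bP^1)^3$ be a smooth surface of degree $(2,2,2)$ and geometric Picard number $3$, over a number field $K$ of degree at most $d$. Every divisor class has square divisible by $4$, so there is no $(-2)$-curve. The three covering involutions generate a free product of three groups of order $2$, which contains elements of arbitrarily large entropy. By Theorem~\ref{entropy}, every word of positive entropy in these involutions has at most $B'(d)$ periodic points in $X(K)$, whatever its length and whatever the coefficients of $X$.
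\end{example}

\end{document}
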